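\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1:}\ \itshape}{\par\medskip}
\newenvironment{rmk}[1]{\par\medskip\noindent\textbf{#1:}\ }{\par\medskip}
\newenvironment{pf}[1][Proof]{\par\noindent\textit{#1.}\ }{\hfill$\blacksquare$\par\medskip}

\title{Unbounded Negativity on One-Point Blow-ups\\ of a Fixed Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We construct a smooth complex projective surface $X$ such that the
blow-ups of $X$ at a single point contain smooth irreducible curves of
arbitrarily negative self-intersection. Thus the negativity of $\Bl_xX$ admits
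no bound independent of $x$, and the one-point Harbourne constant of $X$ is
$-\infty$. Such surfaces exist in every Kodaira dimension. One can take $X$
rational, or minimal of general type.
\end{abstract}

\section{Introduction}

We work over $\mathbb{C}$. The question studied here comes from the following
conjecture.

\begin{stmt}{Conjecture 1.1 (Bounded Negativity)}
On a smooth projective surface, the self-intersection numbers of integral
curves are bounded below.
\end{stmt}

It is not known how this property behaves under one blow-up
\textbf{[Bau2, Section 1]}. We consider the uniform form of that problem.

\begin{stmt}{Question 1.2}
Let $X$ be a smooth projective surface. Is there a constant $b$ such that
$C^2\geq -b$ for every point $x\in X$ and every integral curve
$C\subset\Bl_xX$?
\end{stmt}

Such a bound was proposed in \textbf{[Bau1, Section 3.6]} as a way to answer
Demailly's question \textbf{[Dem, Question 6.9]} whether the Seshadri constants
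of ample line bundles on a fixed surface are bounded away from zero. See also
\textbf{[Jac, Section 5]}. Question 1.2 is also the first case of the
finiteness problem for the Harbourne constants of \textbf{[Bau2, Section 2]},
\[
H(X;s)=\inf\ \frac1s\Big(C^2-\sum_{i=1}^s(\operatorname{mult}_{x_i}C)^2\Big),
\]
where $C\subset X$ runs over reduced curves and $x_1,\dots,x_s$ over distinct
points.

On the positive side there is the following bound. It extends a result of
\textbf{[Bau1]} for surfaces of nonnegative Kodaira dimension.

\begin{stmt}{Theorem 1.3 ([Hao, Lemma 2.2.1 and Theorem 2.2.7])}
If $h^0(-K_X)=0$, every integral curve $C\subset X$ of geometric genus $g$
satisfies
\[
C^2\geq\min\{K_X^2+\chi(\OO_X)-3,\ K_X^2-3c_2(X)+2-2g\}.
\]
\end{stmt}

The hypothesis passes to $\Bl_xX$, whose Chern numbers do not depend on $x$. So
for these surfaces Question 1.2 has a positive answer for curves of bounded
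genus. On the negative side, Miranda's examples \textbf{[Laz, Example 5.2.1]}
give very negative curves after one blow-up, but on surfaces of growing Picard
number. Roulleau \textbf{[Rou]} showed that $\inf_sH(\PP^2;s)\leq-4$. In positive
characteristic, Conjecture 1.1 itself fails for some rational surfaces
\textbf{[CvD]}.

We show that the answer to Question 1.2 is no.

\begin{stmt}{Theorem 1.4}
\textup{(1)} There is a smooth projective rational surface $X$ of Picard number
$13$ with the following property. For infinitely many primes $n$, there are a
point $x_n\in X$ and a smooth irreducible curve $C_n\subset\Bl_{x_n}X$ with
\[
C_n^2=-\frac{2(n+2)}{3},\qquad g(C_n)=\frac{(n-1)^2}{2}.
\]

\textup{(2)} For each $\kappa\in\{0,1,2\}$ there is a smooth projective surface
$X$ of Kodaira dimension $\kappa$ such that, for infinitely many primes $n$, some
one-point blow-up of $X$ contains a smooth irreducible curve of
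self-intersection $-4(n+2)/3$. For $\kappa=2$ one can take $X$ minimal.

In all these cases $H(X;1)=-\infty$.
\end{stmt}

\begin{rmk}{Remark 1.5}
The surface $X$ is fixed and exactly one point moves. The same statement with
no moving point would be a counterexample to Conjecture 1.1. We do not decide
that conjecture, nor Demailly's question.
\end{rmk}

The proof has two main steps. In Section 2 we construct a Halphen surface of
index $n$, and pull back the graph of a Pad\'e approximant to get a very negative
curve on a blow-up of it at three points. These surfaces depend on $n$. In
Section 3 we find a ruling such that one elementary transformation removes the
dependence on $n$, up to finitely many possibilities. The moving point is the
center of the inverse transformation. Section 4 deduces part (2) by double
covers.

Several ingredients are known. For Halphen surfaces see \textbf{[CD]}. Pad\'e
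approximants to the cube root are classical in Diophantine approximation
\textbf{[Bak]}. Ramified covers were applied to Harbourne constants and
infinitely near points by Pokora and Ro\'e \textbf{[PR]}. Recovering a rational
surface from the restrictions of its line bundles to an anticanonical curve is
an idea found in \textbf{[Loo]} and \textbf{[Har]}.

\section{Negative curves on blow-ups of Halphen surfaces}

The following data are fixed throughout. Let $\omega=e^{2\pi i/3}$, and let
$E=\mathbb{C}/\ZZ[\omega]$, with origin $o$. Multiplication by $\omega$ has three
fixed points $o_1$, $o_2=-o_1$ and $o_3=o$. Scale the Weierstrass function $\wp$
so that its finite branch values are $1,\omega,\omega^2$. Then
$\wp(\omega z)=\omega\wp(z)$, the zeros of $\wp$ are $o_1,o_2$, and $\wp$ takes
algebraic values at nonzero torsion points. Fix $p\in E$ with $\wp(p)$
transcendental, and put $h=\wp/\wp(p)$.

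The letter $n$ denotes a prime with $n\equiv1\pmod 3$. We usually omit it from
the notation.

\subsection{A Halphen surface $Y$ of index $n$}

Choose $\pi\in\ZZ[\omega]$ of norm $n$, and let $T\cong\ZZ/n$ be the kernel of the
isogeny $\pi:E\to E$. It is stable under $\omega$, and $1-\omega$ is invertible on
$T$. Let $\tau$ be the translation by a generator of $T$, and let
$\rho(z)=\omega z$. They generate a group $G=T\rtimes\langle\rho\rangle$ of order
$3n$ acting on $E$.

The elements $\rho,\tau,(\rho\tau)^{-1}$ have orders $3,n,3$. By the Riemann
existence theorem there is a connected Galois $G$-cover $s:B\to\PP^1$, branched
over $0,1,\infty$, with these monodromies. The cyclic triple cover
$B/T\to\PP^1$ is branched over $0$ and $\infty$, so $B/T$ is a projective line with
a coordinate $t$ such that $t^3=s$. After replacing $s,t$ by their reciprocals if
necessary, we have $t(\rho b)=\omega t(b)$. The cyclic cover $t:B\to\PP^1$ of
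degree $n$ is totally ramified over $t^3=1$ and unramified elsewhere.

Let $G$ act diagonally on $E\times B$. The subgroup $T$ acts freely, so
$V=(E\times B)/T$ is a smooth projective surface. The element $\rho$ induces an
automorphism $\sigma$ of $V$ of order $3$. Define
\[
\varphi:V\to E\times\PP^1,\qquad [z,b]\mapsto(\pi z,\,t(b)).
\]
This is a cyclic cover of degree $n$, whose group is $T$ acting on the factor
$B$. It is totally ramified over the three curves $t^3=1$ and \'etale elsewhere.
The automorphism $\sigma$ covers $(z,t)\mapsto(\omega z,\omega t)$.

\begin{stmt}{Lemma 2.1.1}
The automorphism $\sigma$ has exactly six fixed points, one over each of the
points $(o_i,0)$ and $(o_i,\infty)$. Its tangent eigenvalues are
$(\omega,\omega)$ at the former and $(\omega,\omega^2)$ at the latter.
\end{stmt}

\begin{pf}
Every fixed point lies over one of these six points. The fiber of $\varphi$ over
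such a point is a $T$-torsor, on which $\sigma$ acts by an affine map with linear
part $\omega$. Since $1-\omega$ is invertible on $T$, there is exactly one fixed
point in the fiber. As $\varphi$ is \'etale there, the eigenvalues can be read off
on $E\times\PP^1$.
\end{pf}

Let $\widetilde Y$ be the minimal resolution of $W=V/\langle\sigma\rangle$. Over
$(o_i,0)$ there is an exceptional $(-3)$-curve $\widetilde A_i$. Over
$(o_i,\infty)$ there is a chain of two $(-2)$-curves $M_i,L_i$, where $M_i$ is the
one meeting the strict transform of $\{t=\infty\}$.

The function $s=t^3$ defines an elliptic fibration on $\widetilde Y$, with fiber
class $F$. Its fibers over $s\neq0,1,\infty$ are smooth. Its fibers over
$0,\infty,1$ are, respectively,
\[
3\Gamma+\widetilde A_1+\widetilde A_2+\widetilde A_3,\qquad
3\Gamma'+\sum_{i=1}^3(2M_i+L_i),\qquad nD.
\]
Here $\Gamma$ and $\Gamma'$ are smooth rational curves, with $\Gamma^2=-1$ and
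$\Gamma'^2=-2$. The curve $D$ is the image of
$\varphi^{-1}(E\times\{1\})_{\rm red}$. Since $\sigma$ permutes the three
ramification curves of $\varphi$, the map $V\to W$ is an isomorphism from an
analytic neighborhood of this curve onto a neighborhood of $D$. \emph{We always
identify $D$, and its later strict transforms, with $E$ by means of $\varphi$.}

Let $\widetilde Y\to Y$ be the contraction of $\Gamma$ to a point $q$. The images
$A_1,A_2,A_3$ of the $\widetilde A_i$ are $(-2)$-curves which meet pairwise
transversally at $q$ and nowhere else. Put $N_i=M_i+2L_i$.

\begin{stmt}{Proposition 2.1.2}
\textup{(1)} The surface $Y$ is rational of Picard number $10$. We have
$K_Y\sim-D$ and $D^2=0$, and $\OO_D(D)$ has order exactly $n$.

\textup{(2)} There are a class $\Phi\in\Pic Y$ and divisors $R_1,R_2,R_3$ on $Y$
such that
\[
\Phi\sim 3R_i+A_i+N_i,\qquad R_i|_D=o_i\qquad(i=1,2,3),
\]
\[
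\Phi^2=n^2,\quad \Phi\cdot D=3,\quad \Phi\cdot A_i=\Phi\cdot\Gamma'=n,\quad
\Phi\cdot M_i=\Phi\cdot L_i=0.
\]
\end{stmt}

\begin{pf}
(1) The fibration on $Y$ is relatively minimal, with singular fibers of types
$IV$, $IV^*$ and ${}_nI_0$. Hence $c_2(Y)=4+8=12$ and $\chi(\OO_Y)=1$. Kodaira's
canonical bundle formula \textbf{[BHPV, V.12]} gives $K_Y\sim-F+(n-1)D\sim-D$.
So all plurigenera vanish, the irregularity is $0$, and $Y$ is rational by
Castelnuovo's criterion. Its Picard number is $c_2(Y)-2=10$. For a multiple
fiber $nD$, the bundle $\OO_D(D)$ has order $n$ \textbf{[BHPV, III.8]}.

(2) The first component of $\varphi$ induces a second fibration
$\widetilde Y\to E/\langle\omega\rangle\cong\PP^1$. Let $\widetilde\Phi$ be its
fiber class. If $z$ is a linear coordinate at $o_i$, the fiber over the image of
$o_i$ is cut out by $z^3$. On the resolutions of the two quotient singularities,
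$z^3$ vanishes to orders $1,1,2$ along $\widetilde A_i,M_i,L_i$. So this fiber is
\[
3\widetilde R_i+\widetilde A_i+M_i+2L_i,
\]
where $\widetilde R_i$ is the curve coming from $\{o_i\}\times\PP^1$. It meets $D$
transversally at $o_i$ only. In particular $\widetilde\Phi\cdot D=3$ and
$\widetilde\Phi\cdot F=3n$. Since $\widetilde\Phi$ is orthogonal to all
$\widetilde A_i,M_i,L_i$, we get
$\widetilde\Phi\cdot\Gamma=\widetilde\Phi\cdot\Gamma'=n$.

Let $\Phi$ and $R_i$ be the images of $\widetilde\Phi$ and $\widetilde R_i$ on
$Y$. The pullback of $\Phi$ to $\widetilde Y$ is $\widetilde\Phi+n\Gamma$, and the
stated intersection numbers follow.
\end{pf}

\subsection{A curve with two points of multiplicity $n$}

We first need a rational function with only three critical points.

\begin{stmt}{Lemma 2.2.1}
There is $\gamma\in\mathbb{Q}(u)$ of degree $(3n-1)/2$ with the following
properties.

\textup{(1)} $\gamma(\omega u)=\omega\gamma(u)$ and $\gamma(1)=1$.

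\textup{(2)} $\gamma$ has a simple zero at $0$ and a simple pole at $\infty$.

\textup{(3)} $\gamma$ has ramification index $n$ at $1,\omega,\omega^2$, and is
unramified elsewhere.
\end{stmt}

\begin{pf}
Write $n=6l+1$. Consider $\gamma_1=uP_1(u^3)$ and $\gamma_0=P_0(u^3)$, where
$P_0,P_1$ are rational polynomials of degree at most $3l$. There are $n+1$
coefficients, so we can choose $(P_0,P_1)\neq(0,0)$ such that
$\gamma_1-\gamma_0$ vanishes to order at least $n$ at $u=1$. Since $3l<n$, neither
$P_0$ nor $P_1$ is zero. So $\gamma_0,\gamma_1$ are linearly independent.

The Wronskian $\gamma_1'\gamma_0-\gamma_1\gamma_0'$ is therefore nonzero, and its
degree is at most $18l=3(n-1)$. For each $j$, the polynomial
$\omega^{-j}\gamma_1-\gamma_0$ vanishes to order at least $n$ at $\omega^j$, so the
Wronskian vanishes to order at least $n-1$ there. Thus
\[
\gamma_1'\gamma_0-\gamma_1\gamma_0'=c\,(u^3-1)^{n-1},\qquad c\neq0.
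\]
This forces $\deg\gamma_1=9l+1$ and $\deg\gamma_0=9l$. Let $m_0<m_1$ be the
vanishing orders of the pencil $\langle\gamma_0,\gamma_1\rangle$ at $\omega^j$.
Then $m_1\geq n$ and $m_0+m_1-1=n-1$, so $(m_0,m_1)=(0,n)$. A common zero of
$\gamma_0,\gamma_1$ would be a zero of the Wronskian, so there is none. The
function $\gamma=\gamma_1/\gamma_0$ has all the required properties.
\end{pf}

\begin{stmt}{Theorem 2.2.2}
There is an integral curve $C_0\subset\widetilde Y$ of geometric genus
$(n-1)^2/2$ with the following properties.

\textup{(1)} Its only singularities are ordinary $n$-fold points at
$p,-p\in D$, with no branch tangent to $D$.

\textup{(2)} It meets $D$ in $n-1$ further points, transversally. No point of
$C_0\cap D$ is a torsion point of $E$.

\textup{(3)} $C_0^2=2n^2-2(n+2)/3$.
\end{stmt}

\begin{pf}
The map $\gamma\circ h:E\to\PP^1$ has degree $3n-1$. Its graph
$\Delta\subset E\times\PP^1$ has $\Delta^2=2(3n-1)$, and is invariant under
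$(z,t)\mapsto(\omega z,\omega t)$. So $C_V=\varphi^*\Delta$ is
$\sigma$-invariant, and
\[
C_V^2=2n(3n-1).
\]
Away from the curves $t^3=1$, the map $\varphi$ is \'etale and $C_V$ is smooth. By
symmetry it remains to look at $t=1$.

The fiber $\gamma^{-1}(1)$ consists of $u=1$, with multiplicity $n$, and of
$(n-1)/2$ simple points. All of them are nonzero algebraic numbers. The finite
branch values of $h$ are transcendental. Hence $\gamma\circ h$ takes the value
$1$ with multiplicity $n$ at $\pm p$, and simply at $n-1$ other points. At all
these points $\wp$ is transcendental, so none of them is torsion.

Near $t=1$ the cover $\varphi$ is given by $t-1=w^n$. In a suitable local
coordinate $z$ on $E$, the curve $C_V$ has equation $w^n=z^n$ at $\pm p$, and
equation $w^n=z$ at the other $n-1$ points. In particular $C_V$ is reduced. Each
of its components maps onto $\Delta$, and over a point of the second kind the
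fiber of $C_V\to\Delta$ is a single smooth point of $C_V$. So $C_V$ is
irreducible.

Let $C_W\subset W$ be the image of $C_V$, and let $C_0$ be its strict transform
on $\widetilde Y$. We have proved (2), and also (1) away from the exceptional
curves. The graph $\Delta$ contains exactly three of the six points of Lemma
2.1.1, namely $(o_1,0)$, $(o_2,0)$ and $(o_3,\infty)$. At the corresponding fixed
points $C_V$ is a smooth invariant germ, hence a coordinate axis in suitable
coordinates which diagonalize $\sigma$. So $C_0$ is smooth along the exceptional
curves. It meets $\widetilde A_1$, $\widetilde A_2$ and one end of the chain
$M_3+L_3$ transversally, once each, and it misses the other exceptional curves.

Passing from $C_W$ to $C_0$ therefore lowers the self-intersection by $1/3$ for
each of the two $(-3)$-curves and by $2/3$ for the chain. Since $V\to W$ has
degree $3$ and is \'etale in codimension one, $C_W^2=C_V^2/3$. Thus
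\[
C_0^2=\frac{2n(3n-1)}3-\frac43=2n^2-\frac{2(n+2)}3 .
\]

Finally, the normalization of $C_V$ is a cyclic cover of $\Delta\cong E$ of
degree $n$, totally ramified at $3(n-1)$ points and unramified elsewhere. Its
canonical degree is $3(n-1)^2$, and $\sigma$ has three fixed points on it. The
genus $g$ of $C_0$ satisfies $3(2g-2)+6=3(n-1)^2$, so $g=(n-1)^2/2$.
\end{pf}

\begin{stmt}{Corollary 2.2.3}
On the blow-up of $Y$ at $q,p,-p$, the strict transform of $C_0$ is a smooth
irreducible curve of genus $(n-1)^2/2$ and self-intersection $-2(n+2)/3$.
\end{stmt}

\begin{pf}
We have $\widetilde Y=\Bl_qY$. Blowing up $\pm p$ resolves $C_0$ and lowers its
self-intersection by $2n^2$.
\end{pf}

\section{Passing to a surface independent of $n$}

For a divisor class $\alpha$ on a surface containing $D$, let $r(\alpha)\in E$ be
the sum, in the group law of $E$, of a divisor representing $\alpha|_D$. The map
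$r$ is a homomorphism. On $Y$, the point $r(D)$ has order $n$ by Proposition
2.1.2, so the surfaces $Y$ are pairwise non-isomorphic. We will show that the
$n$-torsion part of $r$ is proportional to the degree on the fibers of a ruling.
An elementary transformation can then cancel it.

\subsection{A ruling of $Y$}

Since $n\equiv1\pmod3$, the formula
\[
f=R_1+R_2+\frac{2n+1}{3}(A_1+A_2)-\frac{n-1}{3}(N_1+N_2)
\]
defines a class in $\Pic Y$. The curves $A_i,M_i,L_i$ are disjoint from $D$, so
$r(f)=o_1+o_2=0$.

\begin{stmt}{Lemma 3.1.1}
We have
\[
f^2=0,\quad f\cdot D=2,\quad f\cdot\Phi=2n^2,\quad f\cdot A_3=2n,\quad
f\cdot L_1=f\cdot L_2=n,
\]
and $f$ is orthogonal to $A_1,A_2,\Gamma',M_1,M_2,M_3,L_3$. Moreover $f$ is
primitive and nef, and $h^0(f)\geq2$.
\end{stmt}

\begin{pf}
By Proposition 2.1.2,
\[
3f=2\Phi+n\beta,\qquad\text{where }\ \beta=2A_1+2A_2-N_1-N_2 .
\]
We have $N_i\cdot L_i=-3$, $N_i\cdot M_i=0$, $N_i\cdot\Gamma'=1$, $N_i^2=-6$ and
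$(A_1+A_2)^2=-2$. Hence $\beta^2=-20$ and $\Phi\cdot\beta=4n$, so
\[
9f^2=4n^2+16n^2-20n^2=0 .
\]
The degrees of $\beta$ on $A_1,A_2,A_3,\Gamma',L_1,L_2$ are $-2,-2,4,-2,3,3$, and
its degrees on $M_i,L_3,D$ are $0$. This gives the other intersection numbers.
The class $f$ is primitive, because $f\cdot D=2$ and $f\cdot L_1=n$ are coprime.

The divisor $D$ is nef and $(K_Y-f)\cdot D<0$, so $h^2(f)=0$. Riemann--Roch gives
$h^0(f)\geq2$. To prove that $f$ is nef, it now suffices to test it on curves $e$
with $e^2<0$. By adjunction, $e$ is a $(-2)$-curve with $D\cdot e=0$, or a
$(-1)$-curve with $D\cdot e=1$. In the first case $e$ is a component of one of
the two reducible elliptic fibers, and we have just seen that $f\cdot e\geq0$. In
the second case $f-2e$ is orthogonal to $D$, and
\[
(f-2e)^2=-4f\cdot e-4 .
\]
If $f\cdot e<0$, the Hodge index theorem forces $f-2e$ to be proportional to
$D$. Then $n=f\cdot L_1=2e\cdot L_1$ is even, a contradiction.
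\end{pf}

Let $\xi\in E$ be the point of order $n$ with $2\xi=r(D)$.

\begin{stmt}{Lemma 3.1.2}
For every $\alpha\in\Pic Y$ we have $r(\alpha)-(\alpha\cdot f)\xi\in E[9]$.
\end{stmt}

\begin{pf}
Consider the homomorphism $\varepsilon(\alpha)=r(\alpha)-(\alpha\cdot f)\xi$. It
vanishes on $D$, by the choice of $\xi$. It vanishes on the components of the
reducible elliptic fibers, since they are disjoint from $D$ and their
intersection numbers with $f$ are divisible by $n$. It vanishes on $\Phi$, since
$\Phi|_D\sim3o$ and $\Phi\cdot f=2n^2$. Thus it vanishes on the sublattice
spanned by
\[
A_1,A_2;\qquad \Gamma',M_1,M_2,M_3,L_1,L_2;\qquad D,\Phi .
\]
The first two groups span mutually orthogonal root lattices of types $A_2$ and
$E_6$, each of discriminant $3$. Both are orthogonal to $D$, while $D^2=0$ and
$D\cdot\Phi=3$. So the Gram determinant of these ten classes has absolute value
$3\cdot3\cdot3^2=81$. As $\Pic Y$ is unimodular of rank $10$, the sublattice has
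index $9$. Hence $9\varepsilon=0$.
\end{pf}

\begin{stmt}{Lemma 3.1.3}
Let $a\in D$ be a point of order $n$. There is a smooth rational curve
$Q\in|f|$ which meets $D$ transversally at $a$ and $-a$ and nowhere else. It is
disjoint from $A_1$ and $A_2$, and contains none of the points $q,p,-p$.
\end{stmt}

\begin{pf}
Since $h^0(f)\geq2$, some $Q\in|f|$ passes through $a$. Let $e$ be a component of
$Q$ through $a$. As $f$ is nef and $f^2=0$, we have $e\cdot f=0$. In particular
$e\neq D$.

Suppose that $e^2<0$. Since $e$ meets $D$, it is a $(-1)$-curve and $e|_D=a$.
Lemma 3.1.2 then gives $a=r(e)\in E[9]$, which is false. So $e$ is proportional
to $f$ by the Hodge index theorem. Since $f$ is primitive, $Q=e$. By adjunction
$Q$ is smooth and rational.

From $f\cdot D=2$ and $r(f)=0$ we see that $Q|_D$ consists of the two distinct
points $a$ and $-a$. They differ from $\pm p$, which are not torsion. Finally
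$f\cdot A_1=f\cdot A_2=0$, so $Q$ misses $A_1$ and $A_2$, and hence $q$.
\end{pf}

\subsection{Elementary transformations of $Y$}

Fix $k\in\{1,2\}$. Theorem 1.4(1) uses $k=1$, and Section 4 uses $k=2$. Let
$a\in D$ be the point of order $n$ with $ka=\xi$, and take $Q$ as in Lemma 3.1.3.

Blow up $Y$ at $a$. If $k=2$, blow up once more, at the point of the strict
transform of $D$ lying over $a$. Call the resulting surface $Y^+$, and let
$e_1,\dots,e_k$ be the total transforms of the exceptional curves. The strict
transform of $D$ is anticanonical on $Y^+$, and $r(e_i)=a$.

The strict transform of $Q$ is a $(-1)$-curve of class $f-e_1$. Contract it. If
$k=2$, the $(-2)$-curve of class $e_1-e_2$ meets it once and so becomes a
$(-1)$-curve, which we contract as well. We obtain a smooth rational surface $S$
of Picard number $10$.

Each contracted $(-1)$-curve meets the anticanonical curve once. So $D$ maps
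isomorphically to a smooth anticanonical curve on $S$, with $D^2=0$. The morphism
$Y^+\to S$ is the blow-up of the point $y=-a\in D$, followed, if $k=2$, by the
blow-up of the point of the strict transform of $D$ over $y$. Its total
exceptional classes are the $f-e_i$.

These operations take place away from $A_1$, $A_2$ and $\pm p$. Thus $A_1,A_2$
are $(-2)$-curves on $S$ which meet only at $q$, and $\pm p$ are points of
$D\subset S$. Put
\[
X_n=\Bl_{q,p,-p}\,S,\qquad Z_n=\Bl_{q,p,-p}\,Y^+ .
\]

\begin{stmt}{Lemma 3.2.1}
We have $r(\Pic S)\subset E[9]$ and $r(K_S)=0$.
\end{stmt}

\begin{pf}
Pullback identifies $\Pic S$ with the orthogonal complement of the classes
$f-e_i$ in $\Pic Y^+$, and it is compatible with $r$. This complement consists of
the classes
\[
\alpha-(\alpha\cdot f)(e_1+\dots+e_k),\qquad\alpha\in\Pic Y .
\]
On such a class, $r$ takes the value
$r(\alpha)-(\alpha\cdot f)ka=r(\alpha)-(\alpha\cdot f)\xi$, which lies in $E[9]$ by
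Lemma 3.1.2. The class $-K_S$ pulls back to $-K_Y+kf-2\sum e_i$, on which $r$
takes the value $2\xi+0-2ka=0$.
\end{pf}

\begin{stmt}{Theorem 3.2.2}
As $n$ varies, the surfaces $X_n$, together with the embeddings
$E=D\hookrightarrow X_n$, fall into finitely many isomorphism classes.
\end{stmt}

\begin{pf}
Since $-K_S$ is nef, $S$ has no curve of self-intersection less than $-2$. Being
rational of Picard number $10$, it dominates a one-point blow-up of a Hirzebruch
surface $\mathbb{F}_m$. Necessarily $m\leq2$, and if $m=2$ the point is not on the
negative section. In each case this blow-up dominates $\PP^2$. So there is a
morphism $S\to\PP^2$ which is a composition of nine point blow-ups.

At every step the contracted curve meets the image of $D$ once. Hence $D$ maps
isomorphically to a plane cubic, and every center lies on the strict transform
of this cubic. Let $\ell$ be the pullback of a line to $S$, and let
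$\epsilon_1,\dots,\epsilon_9$ be the total exceptional classes. The $i$-th center
is the point $r(\epsilon_i)$ of $E$, and the plane embedding of $E$ is given by the
complete linear system of degree $3$ with sum $r(\ell)$. So the ten points
\[
r(\ell),\ r(\epsilon_1),\dots,r(\epsilon_9)
\]
determine $S$ together with the embedding $E\hookrightarrow S$. By Lemma 3.2.1
they lie in the finite set $E[9]$. This leaves finitely many possibilities for
$(S,E\hookrightarrow S)$.

The points $\pm p\in E$ do not depend on $n$. The point $q$ is the intersection
point of two $(-2)$-curves of $S$, so it remains to see that $S$ has only finitely
many $(-2)$-curves. Their classes lie in $D^\perp$, and $D^\perp/\ZZ D$ is a
negative definite lattice, which has finitely many vectors of square $-2$. Two
$(-2)$-curves with the same class modulo $D$ have intersection number $-2$, so
they coincide.
\end{pf}

\begin{pf}[Proof of Theorem 1.4(1)]
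Take $k=1$. Then $Z_n=\Bl_yX_n$. On the other hand, $Z_n$ is obtained from the
surface of Corollary 2.2.3 by blowing up the torsion point $a\in D$, which is not
on $C_0$ by Theorem 2.2.2(2). So the strict transform $C_n\subset Z_n$ of $C_0$ is
smooth and irreducible, of genus $(n-1)^2/2$, with $C_n^2=-2(n+2)/3$.

There are infinitely many primes $n\equiv1\pmod3$. By Theorem 3.2.2, infinitely
many of the $X_n$ are isomorphic to a single surface $X$. It is rational, of
Picard number $10+3=13$. The curve $C_n$ is the strict transform of its image in
$X$, so $H(X;1)=-\infty$.
\end{pf}

\section{Surfaces of nonnegative Kodaira dimension}

Now take $k=2$. By Theorem 3.2.2 there is an infinite set of primes $n$ for which
$(X_n,D)$ is isomorphic to one fixed pair $(X,D)$. We restrict to these primes,
and write $y_n\in D$ for the point $y$.

The strict transform $C_n\subset Z_n$ of $C_0$ is again smooth and irreducible,
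with $C_n^2=-2(n+2)/3$. It meets $D$ transversally in $n-1$ points. Since
$a\notin C_0$, it is disjoint from the $(-2)$-curve $e_1-e_2$, which is the strict
transform of the first exceptional curve of $Z_n\to X$.

\begin{stmt}{Lemma 4.1.1}
Let $J\subset X$ be a smooth curve, possibly disconnected and transversal to $D$,
with $D+J\in|2\mathcal{L}|$ for a line bundle $\mathcal{L}$. Assume that for every
$n$ the curve $J$ avoids $y_n$ and $C_n\cap D$, and is transversal to $C_n$. Let
$X'$ be the minimal resolution of the double cover of $X$ branched along $D+J$,
and let $x_n\in X'$ be the point over $y_n$. Then $\Bl_{x_n}X'$ contains a smooth
irreducible curve of self-intersection $-4(n+2)/3$.
\end{stmt}

\begin{pf}
Choose coordinates $(u,v)$ at $y_n$ with $D=\{v=0\}$, so that the cover is
$v=w^2$. Let $\overline Z_n$ be the blow-up of $X$ along the ideal $(u^2,v)$. It is
obtained from $Z_n$ by contracting the $(-2)$-curve $e_1-e_2$. So $C_n$ lies in
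the smooth locus of $\overline Z_n$, with the same self-intersection.

The ideal $(u^2,v)$ pulls back to $(u^2,w^2)$, which becomes invertible on
$\Bl_{x_n}X'$. We obtain a morphism $\Bl_{x_n}X'\to\overline Z_n$ of degree $2$.
Over the smooth points of $\overline Z_n$ on the exceptional curve, it is given by
\[
(u,\,w/u)\mapsto(u,\,v/u^2)=(u,\,(w/u)^2).
\]
Thus over a neighborhood of $C_n$ it is a double cover branched exactly along the
strict transform of $D+J$. The curve $C_n$ meets this branch curve, and does so
transversally. Its preimage is therefore smooth and connected, of
self-intersection $2C_n^2$.
\end{pf}

\begin{pf}[Proof of Theorem 1.4(2)]
For $\kappa=2$, choose $\mathcal{L}$ such that $K_X+\mathcal{L}$ is ample and
$2\mathcal{L}-D$ is very ample. A very general $J\in|2\mathcal{L}-D|$ satisfies the
countably many conditions of Lemma 4.1.1. The double cover has only ordinary
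double points, so $K_{X'}$ is the pullback of $K_X+\mathcal{L}$. It is nef and big,
and $X'$ is minimal of general type.

For $\kappa=0,1$, the proof of Theorem 3.2.2 allows us to assume that the
blow-down $X\to S$ is also the same for all $n$. By Lemma 3.2.1, $\OO_D(D)$ is
trivial on $S$. Since $h^1(\OO_S)=0$, the system $|D|=|-K_S|$ is a base point free
elliptic pencil. Let $J$ be the union of the two exceptional curves of $X$ over
$\pm p$ and of $2\kappa+1$ very general members of this pencil. Then $D+J$ is the
pullback of $2\kappa+2$ fibers, so its class is divisible by $2$. The conditions
of Lemma 4.1.1 hold for the exceptional curves by Theorem 2.2.2(1), and for the
very general fibers by generic smoothness.

The surface $X'$ is birational to the double cover of $S$ branched along
$2\kappa+2$ smooth fibers. The canonical class of that cover is the pullback of
$K_S+(\kappa+1)D\sim\kappa D$. Hence $X'$ has Kodaira dimension $\kappa$.
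\end{pf}

\bigskip
\noindent\textbf{References}
\medskip

\begingroup
\setlength{\parindent}{0pt}\setlength{\parskip}{4pt}

\textbf{[Bak]} A. Baker. Rational approximations to $\sqrt[3]{2}$ and other
algebraic numbers. Quart. J. Math. Oxford 15 (1964).

\textbf{[Bau1]} Th. Bauer et al. Recent developments and open problems in linear
series. In: Contributions to Algebraic Geometry, EMS, 2012, 93--140.
arXiv:1101.4363.

\textbf{[Bau2]} Th. Bauer, S. Di Rocco, B. Harbourne, J. Huizenga, A. Lundman,
P. Pokora, T. Szemberg. Bounded negativity and arrangements of lines. Int. Math.
Res. Not. (2015). arXiv:1407.2966.

\textbf{[BHPV]} W. Barth, K. Hulek, C. Peters, A. Van de Ven. Compact Complex
Surfaces. Second edition, Springer, 2004.

\textbf{[CD]} S. Cantat, I. Dolgachev. Rational surfaces with a large group of
automorphisms. J. Amer. Math. Soc. 25 (2012).

\textbf{[CvD]} R. Cheng, R. van Dobben de Bruyn. Unbounded negativity on rational
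surfaces in positive characteristic. J. Reine Angew. Math. 783 (2022).

\textbf{[Dem]} J.-P. Demailly. Singular Hermitian metrics on positive line
bundles. In: Complex Algebraic Varieties, Lecture Notes in Math. 1507, Springer,
1992.

\textbf{[Hao]} F. Hao. Weak bounded negativity conjecture. Proc. Amer. Math. Soc.
147 (2019). Numbering as in the arXiv version of August 2017.

\textbf{[Har]} B. Harbourne. Blowings-up of $\PP^2$ and their blowings-down. Duke
Math. J. 52 (1985).

\textbf{[Jac]} C. J. Jacob. Lower bounds for Seshadri constants on blow ups of
$\PP^2$. arXiv:2404.11906.

\textbf{[Laz]} R. Lazarsfeld. Positivity in Algebraic Geometry I. Springer, 2004.

\textbf{[Loo]} E. Looijenga. Rational surfaces with an anticanonical cycle. Ann.
of Math. 114 (1981).

\textbf{[PR]} P. Pokora, J. Ro\'e. Harbourne constants, pull-back clusters and
ramified morphisms. Results Math. 74 (2019).

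\textbf{[Rou]} X. Roulleau. Bounded negativity, Miyaoka--Sakai inequality, and
elliptic curve configurations. Int. Math. Res. Not. (2017).

\endgroup
\end{document}
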